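\documentclass[11pt,leqno]{amsart}
\usepackage[a4paper,textwidth=145mm,textheight=220mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Cone}{\mathbf C}
\newcommand{\V}{\mathcal V}
\newcommand{\Odd}{\mathcal O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks[2]
\title[Yau's conjecture up to area $8\pi$]{YAU'S FIRST EIGENVALUE CONJECTURE FOR
MINIMAL SURFACES\\ OF LARGE GENUS AND AREA AT MOST $8\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
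\begin{abstract}
We prove Yau's conjecture $\lambda_1=2$ for every closed embedded minimal
surface in the unit three-sphere whose area is at most $8\pi$ and whose genus
is sufficiently large. The first eigenspace is spanned by the coordinate
functions. No symmetry or curvature condition is imposed, so the result applies
to every minimal surface of least area in a given large genus. It follows that
these surfaces minimize the Willmore energy in their conformal classes and are
determined up to congruence by their conformal structures.
\end{abstract}
\maketitle

\section{Introduction}

On a closed minimal hypersurface $M^n$ of the unit sphere $S^{n+1}$, the
coordinate functions are eigenfunctions of $\Delta=-\dv\nabla$ with eigenvalue
$n$. Yau \cite[Problem~100]{Yau} conjectured that
\[
 \lambda_1(M)=n
\]
whenever $M$ is embedded. Kusner and Wang \cite[Conjecture~4.8]{KW} conjecture
further that the coordinate functions span the first eigenspace. The basic
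general estimate is the bound $\lambda_1\ge n/2$ of Choi and Wang \cite{CW}.

One group of known cases is defined by curvature conditions. Tang and Yan
\cite{TY} settled the isoparametric case. Ge and Yang \cite{GY} obtained it
again from a sharp estimate for the Dirac operator, and Chen \cite{Chen} treated
hypersurfaces of constant scalar curvature. In $S^3$ these conditions leave only
the great sphere and the Clifford torus. They are also the only embedded minimal
surfaces of genus at most one \cite{Alm66,Bre}; see \cite{Zhao} for a spinorial
proof in genus one.

In higher genus the known cases rely on symmetry. Choe and Soret \cite{CS}
proved the conjecture for the surfaces of Lawson \cite{Law} and of Karcher,
Pinkall, and Sterling. Kusner and McGrath \cite{KM} treated certain symmetric
doublings of the equator, and Pigazzini \cite{Pig} treated stacked Clifford
tori. Karpukhin, Kusner, McGrath, and Stern \cite{KKMS} constructed many
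symmetric surfaces which satisfy $\lambda_1=2$ by design. Further references are
collected in \cite[Remark~1.8]{Zhao}.\footnote{A proof of the general conjecture
is proposed in the preprint \cite{Zeng}. The later papers \cite{GY,Pig} treat
the conjecture as open, and so do we.}

Our main theorem assumes only a bound on the area and a bound on the genus.
Throughout, surfaces are closed and connected, and $|M|$ denotes area.

\begin{theorem}\label{thm:main}
There are an integer $g_0\ge2$ and a number $\varepsilon>0$ with the following
property. If $M\subset S^3$ is an embedded minimal surface of genus at least
$g_0$ and $|M|\le8\pi+\varepsilon$, then
\begin{equation}\label{eq:main}
 \lambda_1(M)=2,\qquad
 \ker(\Delta-2)=\{\ip xa:a\in\R^4\}.
\end{equation}
\end{theorem}

The number $8\pi$ is the threshold of Li and Yau \cite{LY}: an immersed minimal
surface of smaller area is embedded. Lawson's surfaces $\xi_{g,1}$ lie below it
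in every genus \cite{Kus}, as do the surfaces of \cite{KKMS} just mentioned.
Theorem~\ref{thm:main} is deduced from the following statement.

\begin{theorem}\label{thm:local}
Let $M_j\subset S^3$ be embedded minimal surfaces converging as varifolds to a
sum $E_1+E_2$ of two great spheres, where $E_1=E_2$ is allowed. Then $M_j$
satisfies \eqref{eq:main} for all large $j$.
\end{theorem}

Our first corollary concerns surfaces for which no symmetry is given in advance.

\begin{corollary}\label{cor:least}
Let $g\ge g_0$. Every immersed minimal surface of genus $g$ in $S^3$ with area
less than $8\pi$ satisfies \eqref{eq:main}. This applies to every surface of
least area among the immersed minimal surfaces of genus $g$.
\end{corollary}

The conformal area theory of Li--Yau \cite{LY} and Montiel--Ros \cite{MR} then
gives the following consequence; compare \cite[\S4]{KW}.

\begin{corollary}\label{cor:conformal}
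Let $M$ and $M'$ be as in Theorem~\ref{thm:main}. Every conformal immersion of
$M$ into a Euclidean space has Willmore energy at least $|M|$. Every conformal
diffeomorphism $M\to M'$ is the restriction of an isometry of $S^3$.
\end{corollary}

We do not prove Yau's conjecture in general. The constants $g_0$ and
$\varepsilon$ come from compactness and are not effective, and surfaces of
larger area are not covered.

We now describe the proof. Convergence of spectra cannot give
Theorem~\ref{thm:local}. Two crossing great spheres consist of four hemispheres,
and on this limit the eigenvalue $2$ has a fifth eigenfunction, whose sign
alternates from one hemisphere to the next. We must decide from which side the
corresponding eigenvalue of $M_j$ approaches $2$. The answer is determined near
the circle of intersection, where the topology of $M_j$ concentrates and where
we have no description of the surface.

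Ge and Yang \cite{GY} test the Laplacian against objects built from ambient
Killing spinors. We use an ambient Killing field. Because $M_j$ is embedded, the
normal component $\psi$ of the rotation about that circle has the same
alternating signs as the fifth eigenfunction. Moreover, $\psi$ is the divergence
of an explicit vector field. Section~\ref{sec:identity} derives from this an
exact energy identity, together with a Hardy inequality which prevents its
negative terms from concentrating. Section~\ref{sec:sheets} shows that a
sequence of counterexamples has four smooth sheets away from a circle, even when
$E_1=E_2$. Section~\ref{sec:blowup} linearizes the identity on these sheets, and
Section~\ref{sec:matching} excludes its remaining null directions. The scheme of
blowing up by an optimal excess after a nonconcentration estimate is due to
Simon \cite{Sim93}; see also Wickramasekera \cite{Wic}. Their estimates use
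points of high density, which a smooth embedded surface does not have.

\section{Preliminaries}\label{sec:prelim}

Let $M\subset S^3\subset\R^4$ be an embedded minimal surface with $|M|\le9\pi$,
position vector $x$, unit normal $\nu$, and shape operator $A$. In any
orthonormal coordinates,
\begin{equation}\label{eq:basic}
 \begin{gathered}
 \Delta x_a=2x_a,\qquad \Delta\nu_a=|A|^2\nu_a,\qquad
 \nabla\nu_a=-A\nabla x_a,\\
 \ip{\nabla x_a}{\nabla x_b}=\delta_{ab}-x_ax_b-\nu_a\nu_b .
 \end{gathered}
\end{equation}
We write $x=(x',y,z)$ and $\nu=(\nu',\nu_y,\nu_z)$, with $x'=(x_1,x_2)$ and
$\nu'=(\nu_1,\nu_2)$. Integrals are over $M$ unless a domain is indicated, and
$\norm\cdot$ is the $L^2$ norm. By \eqref{eq:basic},
\begin{equation}\label{eq:tilt}
 1-\nu_z^2=z^2+|\nabla z|^2,\qquad \int(1-\nu_z^2)=3\norm z^2 .
\end{equation}

The cone $\Cone\subset\R^4$ over $M$ is stationary and has normal $\nu$. We use
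the monotonicity formula and Allard's compactness and regularity theorems
\cite{All,SimGMT}. Monotonicity gives
\begin{equation}\label{eq:area}
 C^{-1}t^2\le|M\cap B_t(p)|\le Ct^2\qquad(p\in M,\ 0<t\le1).
\end{equation}
It also shows that varifold convergence implies Hausdorff convergence of
supports. An eigenfunction with eigenvalue in $(0,2]$ extends to a homogeneous
harmonic function on $\Cone$ of degree at most one. If $u$ is a sum of two such
eigenfunctions, the mean value inequality for the square of its extension gives
\begin{equation}\label{eq:mean}
 \sup|u|\le C\norm u,\qquad
 |u(p)|\le Ct^{-1}\norm u_{L^2(B_t(p))}+Ct\norm u .
\end{equation}

\begin{lemma}\label{lem:limit}
Let $M_j$ be embedded minimal surfaces with $\limsup|M_j|\le8\pi$ and genus
tending to infinity. Then a subsequence converges as varifolds to a sum of two
great spheres.
\end{lemma}

\begin{proof}
A subsequence converges to a stationary integral varifold $V$. By White's
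theorem \cite{Whi}, a limit of stationary integral varifolds which are cycles
modulo two is again such a cycle. This applies to $V$ and to its iterated
tangent cones.

Consider a two-dimensional cone in $\R^3$ of this type, with density less than
two away from its vertex. At each point of its link, the number of incident arcs
is even and less than four. The link is therefore a union of disjoint great
circles of multiplicity one, and the cone is a plane of multiplicity one.

If $V$ had density less than two everywhere, all its tangent cones would thus be
such planes. Allard's theorem would make the convergence smooth and the genus
bounded. Hence some point has density at least two. The cone over $V$ has
density at most two at the origin, so by monotonicity it splits as
$\R\times\Cone'$, where $\Cone'$ has density two. By the preceding paragraph,
$\Cone'$ has density two at a nonzero point and splits again. The remaining
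factor consists of four rays whose unit directions sum to zero. Such rays form
two lines.
\end{proof}

\section{The energy identity}\label{sec:identity}

Fix orthonormal coordinates, and set
\[
 \begin{gathered}
 r=\sqrt{y^2+z^2},\qquad \psi=y\nu_z-z\nu_y,\qquad \sigma=r^2-\psi^2,\\
 J=\nu_z\nabla y-\nu_y\nabla z,\qquad W=y\nabla y+z\nabla z .
 \end{gathered}
\]
These quantities are unchanged by rotations of the $(y,z)$-plane. Since
$y\nu_y+z\nu_z=-x'\cdot\nu'$ and $\nu_y^2+\nu_z^2=1-|\nu'|^2$, we have
\begin{equation}\label{eq:sigma}
 \sigma=(x'\cdot\nu')^2+r^2|\nu'|^2,\qquad 0\le\sigma\le|\nu'|^2 .
\end{equation}
Equations \eqref{eq:basic} and the symmetry of $A$ give
\begin{equation}\label{eq:JW}
 \begin{gathered}
 \dv J=-2\psi,\qquad |J|^2=1-|\nu'|^2-\psi^2,\qquad
 \dv W=1+|\nu'|^2-3r^2,\\
 \ip WJ=(1-r^2)\psi,\qquad |W-\psi J|^2=\sigma(|\nu'|^2-\sigma).
 \end{gathered}
\end{equation}
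The one-form dual to $J$ is closed, since its differential is
$(\tr A)\,dy\wedge dz$. We also have $\nabla\psi-J=-A(y\nabla z-z\nabla y)$ and
\begin{equation}\label{eq:psi}
 |\nabla\psi-J|\le|A|\sqrt\sigma,\qquad \Delta\psi=(2+|A|^2)\psi .
\end{equation}
The tangent plane of $M$ is Hodge dual to $x\wedge\nu$, so $dx_1\wedge dx_2$
equals $\psi$ times the area form, up to a constant sign.

For a smooth function $u$, define
\[
 Q(u)=\int\bigl(|\nabla u|^2-2u^2\bigr),\qquad \xi=\nabla u-J,\qquad
 D=(u-\psi)^2+\sigma=r^2-2u\psi+u^2 .
\]

\begin{proposition}\label{prop:identity}
Every smooth function $u$ satisfies
\begin{equation}\label{eq:identity}
 Q(u)=\int\bigl(|\xi|^2+2|\nu'|^2-2(u-\psi)^2-3\sigma\bigr).
\end{equation}
In particular, if $Q(u)\le0$, then
\begin{equation}\label{eq:coercive}
 |Q(u)|+\int\bigl(|\xi|^2+2|\nu'|^2\bigr)\le3\int D .
\end{equation}
\end{proposition}

\begin{proof}
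Since $\int\ip{\nabla u}J=2\int u\psi$, expanding the squares gives
\[
 \int\bigl(|\xi|^2-2(u-\psi)^2\bigr)=Q(u)+\int\bigl(1-|\nu'|^2-3\psi^2\bigr).
\]
Subtracting $\int\dv W=0$ turns the last integral into
$\int(3\sigma-2|\nu'|^2)$.
\end{proof}

The next lemma controls the negative terms of \eqref{eq:identity} near the
circle $\{r=0\}$. It involves neither the curvature nor the topology of $M$.

\begin{lemma}\label{lem:hardy}
For each $K$ there are $\tau_0>0$ and $C$ such that, if $0<\tau\le\tau_0$ and
$|u|\le K\tau$ on $\{r\le2\tau\}$, then
\[
 \int_{\{r<\tau\}}D\le C\tau\int\bigl(|\xi|^2+|\nu'|^2\bigr)
   +C\int_{\{\tau<r<2\tau\}}D .
\]
\end{lemma}

\begin{proof}
Consider the vector field
\[
 Y=u(r^2+u^2)J-2u^2W=uDJ-2u^2(W-\psi J).
\]
Differentiating the first expression and using \eqref{eq:JW}, we find
\begin{align*}
 \dv Y={}&(1-r^2-2u\psi)D+(r^2+7u^2)\sigma-(r^2+5u^2)|\nu'|^2\\
 &+\bigl\langle\xi,\ \bigl(D+2u(u-\psi)\bigr)J-4u(W-\psi J)\bigr\rangle .
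\end{align*}
Put $t=(K+2)\tau$. On $\{r\le2\tau\}$ we have $\sqrt D\le r+|u|\le t$. Also
$|J|\le1$ and $|W-\psi J|\le\min\{\sqrt D,|\nu'|^2\}$. The inner product is
therefore at most $7t\sqrt D\,|\xi|$ in absolute value. For small $\tau$ this
gives
\[
 \dv Y\ge\tfrac12D-Ct^2\bigl(|\xi|^2+|\nu'|^2\bigr),\qquad
 |Y|\le tD+2t^2|\nu'|^2 .
\]
Multiply the first inequality by the cutoff which is $1$ for $r\le\tau$, is $0$
for $r\ge2\tau$, and is affine in $r$ in between. Integration by parts proves
the lemma.
\end{proof}

We next compute the linearization of \eqref{eq:identity} on the hemisphere
$P=\{(x',r)\in S^2:r>0\}$. Let $\vartheta$ be the polar angle of $x'$, so that
the area element is $dr\,d\vartheta$. The Fourier modes of a smooth solution of
$\Delta h=2h$ on $P$ are multiples of the Legendre functions
\begin{equation}\label{eq:modes}
 (k+r)T^ke^{\pm\mathrm ik\vartheta},\qquad
 T=\Bigl(\frac{1-r}{1+r}\Bigr)^{1/2},\quad k=0,1,2,\dots
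\end{equation}

\begin{lemma}\label{lem:hemisphere}
Let $h$ and $\varphi$ be smooth solutions of $(\Delta-2)(\cdot)=0$ on $P$.
Extend $\varphi$ homogeneously of degree one to $\R^2\times(0,\infty)$, and let
$N=\pm D_{x'}\varphi$. If $h\in H^1(P)$ and $N\in L^2(P)$, then
\[
 \int_P\bigl(|\nabla h|^2-2h^2\bigr)\ge0,\qquad
 \int_P\bigl((2-3r^2)|N|^2-3(x'\cdot N)^2\bigr)\ge0 .
\]
The first integral vanishes only if $h$ is linear in $(x',r)$, and the second
only if $N$ is constant.
\end{lemma}

\begin{proof}
Both quadratic forms are invariant under rotation in $\vartheta$, so it suffices
to evaluate them on \eqref{eq:modes}. The function $(k+r)T^k$ has value $k$ and
derivative $1-k^2$ at $r=0$. By Green's formula the first form equals
$2\pi k(k^2-1)$.

The second integrand is $3|\partial_\vartheta\varphi|^2-|N|^2$. It vanishes for
$k=0$. For $k\ge1$ it equals
\begin{multline*}
 k^2T^{2k}\Bigl(3(k+r)^2-\frac{(k+r)^2+(1+kr)^2}{1-r^2}\Bigr)\\
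 =k^2\frac{d}{dr}\Bigl[\Bigl(r^3+2kr^2+r+\frac{1-k^2}k\Bigr)T^{2k}\Bigr].
\end{multline*}
Its integral is again $2\pi k(k^2-1)$. The modes $k=0,1$ are the linear
functions.
\end{proof}

\section{Reduction to four sheets}\label{sec:sheets}

Suppose that Theorem~\ref{thm:local} fails. After passing to a subsequence, each
$M=M_j$ carries a function $f$, orthogonal to all linear functions, with
\[
 \Delta f=\lambda f,\qquad 0<\lambda\le2,\qquad \norm f=1 .
\]
Let $\V$ be the span of $f$ and the linear functions. Every $u\in\V$ has mean
zero and satisfies $Q(u)\le0$ and \eqref{eq:mean}. From now on we usually omit
the index $j$ and pass to subsequences without comment. Constants are
independent of $j$.

For $0\le\alpha\le\pi/4$, put
\[
 v_1=-v_3=(\cos\alpha,\sin\alpha),\qquad
 v_2=-v_4=(-\cos\alpha,\sin\alpha),\qquad \epsilon_i=(-1)^{i+1}.
\]
In suitable coordinates, $E_1+E_2$ is the sum of the four hemispheres
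$\{(x',rv_i):(x',r)\in P\}$. We say that $M$ \emph{has four sheets} if, for each
$\tau>0$ and large $j$, the set $M\cap\{r>\tau\}$ consists of four disjoint
graphs converging smoothly to these hemispheres. The sheets meet the circle
$\{r=1\}$ in points $(0,\bar v_i)$, numbered counterclockwise so that
$\bar v_i\to v_i$. We use $(x',r)$ to regard a function on a sheet as a function
on part of $P$.

The circle $\{r=1\}$ enters and leaves a component of $S^3\setminus M$
alternately, and $\psi$ is the component of $\nu$ along this circle. After
choosing the sign of $\nu$, we therefore have
\begin{equation}\label{eq:alternate}
 \psi\to\epsilon_ir\quad\text{on the $i$th sheet.}
\end{equation}

\begin{lemma}\label{lem:transverse}
If $E_1\ne E_2$, then $M$ has four sheets, and $\int D\to0$ for a suitable
multiple $u$ of $f$.
\end{lemma}

\begin{proof}
The first assertion is Allard's theorem. On the sheets, $f$ converges locally
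smoothly to functions $f_i\in H^1(P)$ with $\Delta f_i=\lambda_\infty f_i$ and
$\lambda_\infty\le2$. Since $f$ is bounded, $\sum_i\norm{f_i}^2=1$. Let $b_i$ be
the trace of $f_i$ on $\partial P$.

For a smooth vector field $Z$ and a smooth one-form $\beta$ on $S^3$, we have
$\int\dv_M(fZ)=0$ and $\int d(f\beta)=0$. By the Cauchy--Schwarz inequality, the
region $\{r<\tau\}$ contributes $O(\sqrt\tau)$ to these integrals. They
therefore pass to the limit and give
\[
 \sum_ib_iv_i=0,\qquad \sum_i\epsilon_ib_i=0 .
\]
In the second equation, the orientations of the sheets are read off from
\eqref{eq:alternate}. Hence the four traces agree. The first Dirichlet
eigenfunction of $P$ is $r$, with eigenvalue $2$, so each $f_i-f_k$ is a
multiple of $r$.

Testing the equation for $f$ with smooth functions of $x'$ shows in the same way
that $\sum_if_i$ satisfies the Neumann condition. It is orthogonal to
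$1,x_1,x_2$, which span the Neumann eigenfunctions with eigenvalue at most $2$.
Thus it vanishes, and $f_i=a_ir$ with $\sum_ia_i=0$. Orthogonality to $y$ and
$z$ gives $\sum_ia_iv_i=0$, so $a_i=a\epsilon_i$ with $a\ne0$. The function
$u=f/a$ has the required property by \eqref{eq:alternate}.
\end{proof}

Now suppose that $E_1=E_2$. For each $j$, choose the coordinates so that
$\eta=\norm z$ is as small as possible. Then $0<\eta\to0$, the function $z$ is
orthogonal to $x_1,x_2,y$, and $\hat z=z/\eta$ is uniformly bounded. Let
\[
 \Pi(x)=\frac{(x',y)}{\sqrt{1-z^2}}
\]
be the projection of $M$ to the sphere $E=\{z=0\}$. With a suitable orientation
its Jacobian is $\nu_z(1-z^2)^{-3/2}$, whose absolute value is
$1+O(1-\nu_z^2)$. Let $G\subset E$ be the set of regular values with exactly two
preimages.

We use Almgren's approximation theorem \cite[Corollary~3.11]{Alm}, in the form
given in \cite[Theorem~5.1]{Wic}. It says that a stationary integral varifold
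close to a hyperplane of multiplicity two agrees, in a smaller cylinder, with a
sum of two Lipschitz graphs outside an exceptional set of the hyperplane. The
measure of that set and the mass above it are bounded by a constant times the
squared $L^2$ height. Applied to $\Cone$, it gives
\begin{equation}\label{eq:almgren}
 |U'\setminus G|+|\Pi^{-1}(U'\setminus G)|\le C\int_{\Pi^{-1}(U)}z^2
\end{equation}
for fixed open sets $U'\Subset U\subset E$ and large $j$. The choice $U'=U=E$
is allowed.

For a function $v$ on $M$, let $v_+$ and $v_-$ be its values at the upper and
lower preimages of a point of $G$. The two poles $(0,0,0,\pm1)$ lie in the same
component of $S^3\setminus M$. We let $\nu$ point into that component, so that
$\pm(\nu_z)_\pm>0$. Put
\[
 \Odd v(p)=\sum_{q\in\Pi^{-1}(p)}v(q)\sgn\nu_z(q).
\]
Then $\Odd v=v_+-v_-$ on $G$, and Stokes' theorem gives
\begin{equation}\label{eq:stokes}
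 \int dv\wedge\Pi^*\beta=-\int_E\Odd v\,d\beta
\end{equation}
for one-forms $\beta$ on $E$.

\begin{lemma}\label{lem:double}
If $v$ lies in the span of $f$ and $\hat z$ and $\norm v\le C$, then
\begin{equation}\label{eq:even}
 \int_G(v_++v_-)^2\le C\eta^2 .
\end{equation}
Moreover, after a rotation of the coordinates $(x',y)$, some $u$ in this span
satisfies $\int D\le C\eta^2$.
\end{lemma}

\begin{proof}
It suffices to prove \eqref{eq:even} for $v=f$ and $v=\hat z$. Write
$\Delta v=\mu v$. For $\phi\in C^\infty(E)$, let $\tilde\phi$ be the extension
which is homogeneous of degree zero and independent of $z$. Then
\begin{equation}\label{eq:pullback}
 \Delta(\phi\circ\Pi)=(1-z^2)^{-1}(\Delta_E\phi)\circ\Pi+D^2\tilde\phi(\nu,\nu).
\end{equation}
This differs from $(\Delta_E\phi)\circ\Pi$ by a linear expression in the first
two derivatives of $\phi$, with coefficients $O(1-\nu_z^2)$. Let $\bar v$ be the
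density of the push-forward to $E$ of $v$ times the area measure. By
\eqref{eq:tilt},
\[
 (\Delta_E-\mu)\bar v=\dv\dv a+\dv b,\qquad
 \norm a_{L^1}+\norm b_{L^1}\le C\eta^2 .
\]
The components of $\bar v$ of degrees zero and one are $O(\eta^2)$, because $v$
is orthogonal to $1,x_1,x_2,y$. On the higher spherical harmonics,
$\Delta_E-\mu$ is invertible uniformly for $0\le\mu\le2$. Operators of order
zero are of weak type $(1,1)$ \cite[Chapter~VI]{Stein}, so
$|\{|\bar v|>t\}|\le C\eta^2/t$. Since $\int_G|\bar v-v_+-v_-|\le C\eta^2$, the
same bound holds for $v_++v_-$. This function is bounded, and integration in $t$
proves \eqref{eq:even}.

Choose $u$ in the span so that $\norm u^2=8\pi/3$ and so that $F=1_G\,\Odd u$
has mean zero. By \eqref{eq:almgren} and \eqref{eq:even},
\[
 \norm{\nabla u}^2\le2\norm u^2=\int_EF^2+O(\eta^2).
\]
Solve $\Delta_E\phi=F$. Since $F$ is bounded, so is $\nabla\phi$. The form
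$\beta=\Pi^*(*d\phi)$ thus satisfies
$\norm\beta^2\le2\int_E|\nabla\phi|^2+C\eta^2$. By \eqref{eq:stokes} and
approximation, $\int du\wedge\beta=\int_EF^2$. Hence
\[
 0\le\norm{*du-\beta}^2\le2\int_E|\nabla\phi|^2-\int_EF^2+C\eta^2
 \le-\frac23\int_E(F-F_1)^2+C\eta^2,
\]
where $F_1$ is the component of $F$ of degree one. After a rotation, our
normalization gives $F_1=(2+O(\eta^2))y$. Together with \eqref{eq:even}, this
shows that $u_\pm=\pm y+O(\eta)$ in $L^2(G)$. The same holds for $\psi_\pm$ by
\eqref{eq:tilt}. Thus $\norm{u-\psi}\le C\eta$, while
$\int\sigma\le\int|\nu'|^2\le3\eta^2$.
\end{proof}

\begin{lemma}\label{lem:necks}
In the coordinates of Lemma~\ref{lem:double}, $M$ has four sheets. There are
$a_+,a_->0$ such that the limits of $\hat z$ on the sheets are
\begin{equation}\label{eq:height}
 a_+r,\qquad a_-r,\qquad -a_-r,\qquad -a_+r .
\end{equation}
\end{lemma}

\begin{proof}
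\emph{Step 1: the limit of $\hat z$.}
By \eqref{eq:stokes}, the functions $\Odd\hat z$ are bounded in $BV(E)$. Hence
$\frac12\Odd\hat z$ converges in $L^1$ to a function $q$. By \eqref{eq:even},
$1_G\hat z_\pm\to\pm q$ in $L^2$. Thus $q$ is bounded, nonnegative, and not
identically zero.

Let $U\Subset E\cap\{y>0\}$ be open, with $y\ge2\theta>0$ on $\Pi^{-1}(U)$. Let
$u$ be given by Lemma~\ref{lem:double}. Put $\chi=\chi_0(u)$, where
$\chi_0:\R\to[-1,1]$ is smooth and $\chi_0(t)=\sgn t$ for $|t|\ge\theta$. The
part of $\Pi^{-1}(U)$ on which $|u|<\theta$ has area $O(\eta^2)$. Since
$|\nabla u|\le1+|\xi|$, estimate \eqref{eq:coercive} gives
\[
 \int_{\Pi^{-1}(U)}|\nabla\chi|^2\le C\eta^2 .
\]
Set $w=\chi\hat z$, so that $w-q\circ\Pi\to0$ in $L^2(\Pi^{-1}(U))$. Every
Lipschitz function $\phi$ supported in $\Pi^{-1}(U)$ satisfies
\begin{equation}\label{eq:w}
 \int\bigl(\ip{\nabla w}{\nabla\phi}-2w\phi\bigr)
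 =\int\ip{\nabla\chi}{\hat z\nabla\phi-\phi\nabla\hat z}.
\end{equation}
Taking for $\phi$ the pull-back of a fixed smooth function and using
\eqref{eq:pullback}, we obtain $\Delta_Eq=2q$ on $\{y>0\}$. The same argument
applies on $\{y<0\}$. On each hemisphere, the mean of $q$ in $\vartheta$ is a
multiple of $|y|$. It bounds all the other Fourier modes, because $q\ge0$. The
modes \eqref{eq:modes} with $k\ge1$ do not vanish on the boundary, so
\[
 q=a_\pm|y|\quad\text{on }\{\pm y>0\},\qquad a_\pm\ge0 .
\]
At least one of the two constants is positive. By symmetry assume $a_+>0$.

\emph{Step 2: separation of the sheets over $\{y>0\}$.}
Let $U'\Subset U$. We claim that $|\hat z|>a_+y/4$ on $\Pi^{-1}(U')$ for large
$j$. Suppose this fails at a point $p=p_j$, and put $\varrho=\eta^2$. The
function
\[
 b=\max\{\tfrac34a_+y-w,\,0\}
\]
is bounded and tends to zero in $L^2(\Pi^{-1}(U))$. It is bounded below by a
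positive constant on $M\cap B_\varrho(p)$, because $\hat z$ varies there by at
most $\eta$.

Let $\zeta\ge0$ be a cutoff of fixed size, equal to one near $p$ and supported
in $\Pi^{-1}(U)$. With $t=\ip xp$, set
$\Phi=\zeta\log\bigl(3/(1-t+\varrho^2)\bigr)\ge0$. By \eqref{eq:basic},
\[
 -\Delta\log(1-t+\varrho^2)\ge\frac{2t\varrho^2-(1-t)^2}{(1-t+\varrho^2)^2},
\]
so $\Delta\Phi\ge C^{-1}\varrho^{-2}1_{B_\varrho(p)}-C$. By \eqref{eq:area},
$\norm\Phi\le C$ and $\sup\Phi+\norm{\nabla\Phi}\le C|\log\eta|$. Equation
\eqref{eq:w} remains true with $w-\frac34a_+y$ in place of $w$. Testing it with
$\phi=\Phi b$ and absorbing the term containing $\nabla b$, we get
\[
 \frac12\int b^2\Delta\Phi\le2\int\Phi b^2+C\int\Phi|\nabla\chi|^2
   +C\eta\bigl(\norm{\nabla\Phi}+\sup\Phi\bigr)\longrightarrow0 .
\]
By \eqref{eq:area}, the left side is bounded below by a positive constant. This
proves the claim.

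Over $U'$, the surface therefore splits into its parts in $\{z>0\}$ and
$\{z<0\}$. Each is stationary there and converges with multiplicity one. By
Allard's theorem they are smooth graphs, and elliptic estimates give
$\hat z\to\pm a_+y$ smoothly on them.

\emph{Step 3: positivity of $a_-$.}
Suppose $a_-=0$. Caccioppoli's inequality for $\hat z$, with a cutoff in $y$,
gives
\[
 \limsup_j\,\eta^{-2}\int_{\{y<\tau\}}(1-\nu_z^2)\le C\tau .
\]
On $\{y\ge\tau\}$, Step~2 gives $\nu'=o(\eta)$. Hence $\norm{\nu'}=o(\eta)$ and
$\int_{\{y<0\}}(1-\nu_z^2)=o(\eta^2)$.

Let $\zeta\in C_c^\infty(\R^2\setminus\{0\})$ be nonnegative with integral one.
Let $\kappa\in C_c^\infty(\R)$ be even, equal to one near zero, and
nonincreasing on $[0,\infty)$. The first variation of $\Cone$ along
$\zeta(x')\kappa(y)\partial_y$ gives
\[
 \int_\Cone\zeta\kappa'(1-\nu_y^2)
 =\int_\Cone\kappa\,\nu_y\,\nu'\cdot D\zeta=o(\eta^2).
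\]
By Step~2, the region $\{y>0\}$ contributes $-2+a_+^2\eta^2+o(\eta^2)$ to the
left side. On $\{y<0\}$ we use $1-\nu_y^2\ge|\nu_z|-(1-\nu_z^2)$. The area
formula and \eqref{eq:almgren} show that this region contributes at least
$2-o(\eta^2)$. This contradicts $a_+>0$. Thus $a_->0$, and Step~2 applies over
$\{y<0\}$ as well.
\end{proof}

We now optimize the coordinates and treat both cases together.

\begin{proposition}\label{prop:normal}
Let $\delta^2$ be the minimum of $\int D$ over all orthonormal coordinates and
all $u\in\V$. Then $0<\delta\to0$, and a minimizer can be chosen with the
following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $M$ has four sheets, and \eqref{eq:alternate} holds.
\item Some uniformly bounded linear function $\ell$ has the limits
\eqref{eq:height}, with $a_\pm>0$.
\item There are numbers $\eta=\eta_j>0$ with $|z|\le C\eta$ on $M$. The vectors
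$\bar v_1,\bar v_4$ are symmetric about the $y$-axis. The angle between them and
the angle between $\bar v_2,\bar v_3$ lie in $[\eta/C,C\eta]$.
\item $\sup|(\Delta-2)u|\le C\delta^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The minimum exists because $\V$ is finite dimensional, and $\delta\to0$ by
Lemmas~\ref{lem:transverse} and~\ref{lem:double}. In minimizing coordinates,
\eqref{eq:coercive} gives $\norm{\nu'}\le C\delta$.

If $E_1\ne E_2$, it follows that the new circle $\{r=0\}$ converges to
$E_1\cap E_2$. After a rotation of the $(y,z)$-plane, (a)--(c) hold with
$\ell=z$ and $\eta=1$.

If $E_1=E_2$, keep the previous $\eta$ and put $\ell=\hat z$. Since
$\delta\le C\eta$, equation \eqref{eq:tilt} shows that the old $z$-axis makes an
angle $O(\eta)$ with the new $(y,z)$-plane. We may thus take the new $z$-axis
within $O(\eta)$ of the old one. Let $\tilde y$ be the limit on $E$ of the new
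coordinate $y$, so that $u_\pm\to\pm\tilde y$ for the minimizer $u$. The space
$\V$ has a basis consisting of the old functions $x_1,x_2,y,\hat z$ and the
function of Lemma~\ref{lem:double}. Their limits $x_1,x_2,y,\pm q,\pm y$ are
linearly independent. Hence $\tilde y$ is a combination of $q$ and the old $y$.
As $q$ is not linear, $\tilde y=\pm y$. The new circle therefore converges to
the old one. Lemma~\ref{lem:necks} gives (a)--(c), after a further rotation of
the $(y,z)$-plane by $O(\eta)$. In both cases we replace $(\nu,u)$ by
$(-\nu,-u)$ if necessary.

If $\delta=0$, then $\nu'=0$ and each sheet lies in a great sphere. By
analyticity $M$ would be a great sphere, which is impossible since $|M|\to8\pi$.

Finally, write $u=af+\ell'$ with $\ell'$ linear. The limit $(\epsilon_ir)$ of
$u$ is not a combination of the independent limits of $x_1,x_2,y,\ell$. Thus
$|a|$ is bounded away from zero. Since
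$(2-\lambda)a^2=|Q(u)|\le3\delta^2$ and $(\Delta-2)u=(\lambda-2)af$, we
obtain (d).
\end{proof}

\section{The linearized problem}\label{sec:blowup}

Fix the coordinates and the function $u$ of Proposition~\ref{prop:normal}. By
\eqref{eq:coercive},
\begin{equation}\label{eq:bounds}
 \norm{u-\psi}+\norm\xi+\norm{\nu'}\le C\delta .
\end{equation}
For $v\in\R^2$, let $v^\perp$ be its rotation through $\pi/2$. The cone over the
$i$th sheet is a graph
\begin{equation}\label{eq:graph}
 (y,z)=t\,\bar v_i+\bar\varphi_i(x',t)\,\bar v_i^\perp ,
\end{equation}
where $\bar\varphi_i$ is homogeneous of degree one and $\bar\varphi_i(0,t)=0$.

\begin{lemma}\label{lem:blowup}
There are vectors $\beta_i,c_i\in\R^2$, not all zero, such that on the $i$th
sheet
\[
 \frac{u-\psi}\delta\to\beta_i\cdot x',\qquad
 \frac\xi\delta\to\nabla(\beta_i\cdot x'),\qquad
 \frac{\nu'}\delta\to c_i,\qquad
 \frac{\bar\varphi_i}\delta\to-\epsilon_i\,c_i\cdot x',
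\]
locally smoothly.
\end{lemma}

\begin{proof}
By \eqref{eq:basic}, \eqref{eq:bounds}, and interior estimates, $\nu'/\delta$
converges locally smoothly to some $N_i\in L^2(P)$. We have
\[
 D_{x'}\bar\varphi_i=-\epsilon_i\nu'\sqrt{1+|D\bar\varphi_i|^2}.
\]
Integrating from $x'=0$, we see that $\bar\varphi_i/\delta$ converges to a
function $\varphi_i$ with $N_i=-\epsilon_iD_{x'}\varphi_i$. By the minimal
surface equation $\varphi_i$ is harmonic, so $\Delta\varphi_i=2\varphi_i$ on
$P$. In particular $|A|=O(\delta)$ on compact parts of the sheets.

By \eqref{eq:psi} and Proposition~\ref{prop:normal}(d), both
$(\Delta-2)(u-\psi)$ and $\xi-\nabla(u-\psi)$ are locally $O(\delta^2)$. Hence
$(u-\psi)/\delta\to h_i$ and $\xi/\delta\to\nabla h_i$, where $h_i\in H^1(P)$
and $\Delta h_i=2h_i$.

Fix a small $\tau>0$. Since $|\psi|\le r$ and $\norm{u-\psi}\to0$, estimate
\eqref{eq:mean} gives $|u|\le K\tau$ on $\{r\le2\tau\}$ for large $j$, with $K$
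independent of $\tau$. Lemma~\ref{lem:hardy} yields
\[
 \limsup_j\,\delta^{-2}\int_{\{r<\tau\}}D
 \le C\tau+C\sum_i\int_{P\cap\{\tau<r<2\tau\}}\bigl(h_i^2+|N_i|^2\bigr).
\]
The right side tends to zero with $\tau$. With
$\sigma_i=(x'\cdot N_i)^2+r^2|N_i|^2$, it follows that
\begin{equation}\label{eq:nonzero}
 \sum_i\int_P\bigl(h_i^2+\sigma_i\bigr)=1 .
\end{equation}
Divide \eqref{eq:identity} by $\delta^2$. The negative terms converge, and
Fatou's lemma applies to the positive ones. Therefore
\[
 \sum_i\int_P\bigl(|\nabla h_i|^2-2h_i^2+2|N_i|^2-3\sigma_i\bigr)\le0 .
\]
By Lemma~\ref{lem:hemisphere}, $N_i=c_i$ is constant and
$h_i=\gamma_ir+\beta_i\cdot x'$.

By minimality, $u-\psi$ is orthogonal to $\V$. It is also orthogonal to the
constants, because $\psi$ is a divergence. Testing with $1$, $u$, $y$, and
$\ell$ shows that $(\gamma_1,\dots,\gamma_4)$ is orthogonal to
\[
 (1,1,1,1),\quad(1,-1,1,-1),\quad(1,-1,-1,1),\quad(a_+,a_-,-a_-,-a_+).
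\]
Thus $\gamma_i=0$. By \eqref{eq:nonzero}, the $\beta_i$ and $c_i$ are not all
zero.
\end{proof}

\begin{lemma}\label{lem:relations}
These vectors satisfy
\begin{equation}\label{eq:rel1}
 \sum_i\beta_i=0,\qquad\sum_i\epsilon_i\beta_i=0,\qquad\sum_i\epsilon_ic_i=0 .
\end{equation}
For $a=1,2$, their components satisfy
\begin{equation}\label{eq:rel2}
 \sum_i\bigl(\beta_{ia}v_i+c_{ia}v_i^\perp\bigr)=0,\qquad
 \sum_i\epsilon_i\bigl(\beta_{ia}v_i+2c_{ia}v_i^\perp\bigr)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Each relation comes from an integral of $u-\psi$, $\xi$, and $\nu'$ against
bounded coefficients. By \eqref{eq:bounds}, the region $\{r<\tau\}$ contributes
$O(\delta\sqrt\tau)$. We may therefore divide by $\delta$ and pass to the limit
on the sheets.

The first relation follows from $\int(u-\psi)x_a=0$. The one-form dual to $\xi$
is closed, so its wedge product with $dx_a$ has integral zero. This gives the
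second relation, since the orientations of the sheets alternate. The field
$y\nabla z-z\nabla y$ is divergence free, and its inner product with
$\nabla x_a$ is $-\nu_a\psi$. Hence $\int\nu_a\psi=0$, which gives the third.

Put $X=(y,z)$ and $n=(\nu_y,\nu_z)$. On the $i$th sheet, $X\to rv_i$,
$n\to\epsilon_iv_i^\perp$, and $u\to\epsilon_ir$. Green's formula gives
\[
 \int\ip{X\nabla u-u\nabla X}{\nabla x_a}=\int x_aX(\Delta-2)u=O(\delta^2).
\]
Since $\ip J{\nabla x_a}=-\psi x_a$, the integrand on the left is
\[
 \bigl((u-\psi)x_a+\ip\xi{\nabla x_a}\bigr)X+u\nu_an .
\]
After division by $\delta$ it tends to $r(\beta_{ia}v_i+c_{ia}v_i^\perp)$. This
proves the first equation of \eqref{eq:rel2}.

Finally, $\int D$ is stationary under rotations of the coordinates in the
$(x_a,y)$- and $(x_a,z)$-planes, with $u$ fixed. This means that
\[
 \int\bigl(x_a(X+un^\perp)-u\nu_aX^\perp\bigr)=0 .
\]
We have $X+un^\perp=(u-\psi)n^\perp-(x'\cdot\nu')n+|\nu'|^2X$. Since
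$\int_Px_a^2=\int_Pr^2$, the limit is the second equation of \eqref{eq:rel2}.
\end{proof}

\section{Matching opposite sheets}\label{sec:matching}

One further relation is needed, namely $\sum_ic_i=0$. Together with
\eqref{eq:rel1}, it says that opposite sheets continue one another to first
order. We derive it from the fact that a generic vertical line which meets
$\Cone$ meets it at least twice. We first estimate the set of lines which miss
$\Cone$.

Let $\Pi:M\to E=\{z=0\}$ be the projection in the present coordinates, and put
\[
 H=E\setminus\Pi(M),\qquad S=\{p\in M:|\nu_z(p)|<1/2\}.
\]
Since $\alpha\le\pi/4$, we have $|z|\le9/10$ on $M$ for large $j$.

\begin{lemma}\label{lem:holes}
For each $\theta>0$ there is $C_\theta$ such that
$|H|\le C_\theta\norm{\nu'}^2+\theta|S|$.
\end{lemma}

\begin{proof}
Let $\mathsf p:\R^4\to\R^3$ forget the coordinate $z$. For
$p\notin\mathsf p(\Cone)$, let $\varrho$ be the distance from $p$ to
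$\mathsf p(\Cone)$. We claim that for each $L$ there is $K$ such that one of the
following holds:
\[
 \int_{\Cone\cap\mathsf p^{-1}B_{K\varrho}(p)}|\nu'|^2\ge\frac{\varrho^3}K,
 \qquad
 \mathcal H^3\bigl(\Cone\cap\mathsf p^{-1}B_{2\varrho}(p)\cap
   \{|\nu_z|<\tfrac12\}\bigr)\ge L\varrho^3 .
\]
Otherwise take counterexamples with $K\to\infty$. Translate and rescale so that
$p=0$, $\varrho=1$, and a point of the cone realizing the distance has $z=0$. By
monotonicity, a subsequence converges to a stationary integral varifold. Its
support avoids $\mathsf p^{-1}B_1(0)$ and meets the boundary of this cylinder.
It has $\nu'=0$ almost everywhere, so it is invariant under translations in
$x'$. Its support thus avoids the slab $\{|y|<1\}$ and touches one of the
bounding hyperplanes. By the strong maximum principle \cite{SW}, it contains
that hyperplane. The hyperplane has $\nu_z=0$ and infinite measure in
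$\mathsf p^{-1}B_2(0)$. By lower semicontinuity the second alternative
eventually holds, which proves the claim.

Apply Vitali's covering lemma separately to the points of
$B_1(0)\setminus\mathsf p(\Cone)$ satisfying each alternative. By homogeneity,
the two sets have measure at most $C_K\norm{\nu'}^2$ and $CL^{-1}|S|$, where $C$
is independent of $L$. It remains to take $L$ large.
\end{proof}

\begin{proposition}\label{prop:matching}
The vectors of Lemma~\ref{lem:blowup} satisfy $\sum_ic_i=0$.
\end{proposition}

\begin{proof}
Write $\bar v_i=(\pm\cos\alpha_i,\pm\sin\alpha_i)$, with the signs used in the
definition of $v_i$. Then $\alpha_1=\alpha_4$ and $\alpha_2+\alpha_3$ are
comparable to $\eta$, and each $\alpha_i$ is $O(\eta)$. Let $z_i$ denote $z$ on
the first two sheets and $-z$ on the last two. By \eqref{eq:graph} and
Lemma~\ref{lem:blowup}, the cone over the $i$th sheet is the graph
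\begin{equation}\label{eq:zi}
 z_i=|y|\tan\alpha_i-\delta\,\frac{c_i\cdot x'}{\cos\alpha_i}+o(\delta),
\end{equation}
with the error measured in $C^1$ on compact subsets of $\{y\ne0\}$.

Suppose first that $\eta\le C\delta$ along a subsequence. The first sheet lies
above the fourth, so $z_1+z_4>0$. Divide by $\delta$, let $j\to\infty$, and then
let $y\to0$. We get $(c_1+c_4)\cdot x'\le0$ for every $x'$, so $c_1+c_4=0$.
Likewise $c_2+c_3=0$.

We may therefore assume $\delta=o(\eta)$. Fix a small $\tau>0$ and a nonnegative
$\zeta\in C_c^\infty(\R^2\setminus\{0\})$. Let $Z(y,z)$ be an affine vector
field on the $(y,z)$-plane. The divergence theorem on
$\Cone_\tau=\Cone\cap\{|y|<\tau\}$ gives
\begin{equation}\label{eq:flux}
 \int_{\Cone_\tau}\bigl(\zeta\dv_\Cone Z-(\nu'\cdot D\zeta)(\nu\cdot Z)\bigr)
 =\sum_i\int_{\R^2}\zeta\,Z\cdot T_i\,dx'+O(\delta^2).
\end{equation}
On the right, $Z$ is evaluated on the $i$th sheet at $|y|=\tau$, and $T_i$ is
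the outward unit tangent of the slice $\{x'=\text{const}\}$. The error comes
from $\nu'=O(\delta)$ on this boundary. By \eqref{eq:zi}, $T_i$ makes an angle
$o(\delta)$ with $\bar v_i$.

By \eqref{eq:tilt}, $\norm{\nu_y}\le C\eta$. Taking $Z=\partial_z$ and
$Z=\partial_y$ in \eqref{eq:flux}, we obtain
\[
 \sin\alpha_2-\sin\alpha_3=O(\delta),\qquad
 2\cos\alpha_1-\cos\alpha_2-\cos\alpha_3=O(\eta\delta).
\]
Hence $\alpha_i=\alpha_1+O(\delta)$ for every $i$.

Now put $m=\cos\alpha_1$ and $Z=(1+m^2)y\,\partial_y+m^2z\,\partial_z$. Then
\[
 \dv_\Cone Z=\nu_z^2+m^2+(1+m^2)|\nu'|^2\ge2m|\nu_z|+(|\nu_z|-m)^2 .
\]
The projection $\Pi$ has degree zero modulo two, so almost every point of
$E\setminus H$ has at least two preimages. By the area formula,
\[
 \int_{\Cone_\tau}\zeta|\nu_z|\ge4\tau\int_{\R^2}\zeta-C|H| .
\]
On the support of $\zeta$ we have $|\nu\cdot Z|\le2\tau|\nu_y|+C\eta$. The
second term on the left of \eqref{eq:flux} is therefore at most
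$C\sqrt\tau\,\eta\delta$ in absolute value. On the boundary, \eqref{eq:zi} gives
\begin{align*}
 Z\cdot T_i
 &=\tau\Bigl(\cos\alpha_i+\frac{m^2}{\cos\alpha_i}\Bigr)
   -\delta m^2\tan\alpha_i\;c_i\cdot x'+o(\eta\delta)\\
 &=2m\tau-\delta m\sin\alpha_1\;c_i\cdot x'+o(\eta\delta).
\end{align*}
With $c=\sum_ic_i$, equation \eqref{eq:flux} thus yields
\begin{equation}\label{eq:calibration}
 \int_{\Cone_\tau}\zeta(|\nu_z|-m)^2
 +\delta m\sin\alpha_1\int_{\R^2}\zeta\,c\cdot x'\,dx'
 \le C|H|+C\sqrt\tau\,\eta\delta+o(\eta\delta),
\end{equation}
where $C$ depends on $\zeta$ but not on $\tau$.

On the sheets, $|\nu_z|$ tends to $\cos\alpha\ge1/\sqrt2$, and so does $m$. Thus
$S$ lies in an arbitrarily small neighborhood of $\{r=0\}$, and
$(|\nu_z|-m)^2\ge1/25$ on $S$ for large $j$. For radial $\zeta$, the second
integral in \eqref{eq:calibration} vanishes. We obtain
\[
 |S|\le C|H|+C\sqrt\tau\,\eta\delta+o(\eta\delta).
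\]
Insert this in Lemma~\ref{lem:holes} with $\theta$ small. Since
$\norm{\nu'}^2=O(\delta^2)=o(\eta\delta)$ and $\tau$ is arbitrary, we conclude
that $|H|=o(\eta\delta)$.

Return to \eqref{eq:calibration} with a general $\zeta\ge0$. Divide by
$\eta\delta$, let $j\to\infty$, and then let $\tau\to0$. This gives
$\int\zeta\,c\cdot x'\,dx'\le0$ for every such $\zeta$, and hence $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By \eqref{eq:rel1} and Proposition~\ref{prop:matching},
\[
 \beta_3=-\beta_1,\qquad\beta_4=-\beta_2,\qquad c_3=-c_1,\qquad c_4=-c_2 .
\]
Put $\beta^\pm=\beta_1\pm\beta_2$ and $c^\pm=c_1\pm c_2$. Then \eqref{eq:rel2}
becomes
\begin{align*}
 \beta^-\cos\alpha-c^+\sin\alpha&=0,& \beta^+\sin\alpha+c^-\cos\alpha&=0,\\
 \beta^-\sin\alpha+2c^+\cos\alpha&=0,& \beta^+\cos\alpha-2c^-\sin\alpha&=0 .
\end{align*}
The two columns are linear systems with determinants $1+\cos^2\alpha$ and
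$-(1+\sin^2\alpha)$. Thus all the $\beta_i$ and $c_i$ vanish, contrary to
Lemma~\ref{lem:blowup}. The assumption made at the start of
Section~\ref{sec:sheets} is therefore false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Otherwise there are embedded minimal surfaces $M_j$ of genus at least $j$ and
area at most $8\pi+1/j$ which violate \eqref{eq:main}. This contradicts
Lemma~\ref{lem:limit} and Theorem~\ref{thm:local}.
\end{proof}

\begin{proof}[Proofs of Corollaries~\ref{cor:least} and~\ref{cor:conformal}]
An immersed minimal surface of area less than $8\pi$ is embedded \cite{LY}, and
$|\xi_{g,1}|<8\pi$ for every $g$ \cite{Kus}. This proves
Corollary~\ref{cor:least}.

By \cite{LY}, the Willmore energy of a conformal immersion of $M$ is at least
$\frac12\lambda_1(M)|M|=|M|$. By \cite{MR}, a conformal class on a surface of
positive genus contains at most one metric induced by a minimal immersion into a
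unit sphere by first eigenfunctions. A conformal diffeomorphism $M\to M'$ is
therefore an isometry. By \eqref{eq:main} it has the form $x\mapsto Bx$ with $B$
linear. If $B$ were not orthogonal, $M$ would lie in the zero set of the nonzero
quadratic form $|Bx|^2-|x|^2$. A smooth closed surface in the intersection of
$S^3$ with a quadric cone has genus at most one. Hence $B$ is orthogonal.
\end{proof}

\end{document}
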